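\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Remark}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\mO}{\mathcal O}
\newcommand{\mE}{\mathcal E}
\newcommand{\mI}{\mathcal I}
\newcommand{\mZ}{\mathcal Z}
\newcommand{\mg}{\mathfrak g}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bs}{\backslash}
\newcommand{\ol}{\overline}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\re}{\operatorname{Re}}

\title[An inner product formula for $G_2\times F_4$]
{The Rallis inner product formula for the dual pair $G_2\times F_4$ in $E_8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The minimal automorphic representation of a split or quaternionic group of
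type $E_8$ lifts cusp forms from $G_2$ to $F_4$. We show that the lifts are
square-integrable. Outside the Rallis--Schiffmann family in the split case, we
express their Petersson product as an Euler product, which is governed by the
standard $L$-function at $s=3$. The main step is a Siegel--Weil formula for the
pair $D_4\times D_4$ that allows both members to be isotropic.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Groups}
Let $F$ be a number field with ring of adeles $\A$, and let $J$ be an Albert
algebra over $F$. It determines a group $G$ of type $E_8$ with a dual pair
$G_2\times H$, where $G_2$ is split and $H=\operatorname{Aut}(J)$ has type
$F_4$. We consider two cases.
\begin{itemize}
\item The {\sl split case}: $F$ is arbitrary and $J$ is split.
\item The {\sl quaternionic case}: $F=\mathbb Q$ and $J$ is one of the two
non-split Albert algebras. Then $H(\R)$ is compact or of rank one.
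\end{itemize}
In both cases the minimal representation $\Pi=\otimes_v\Pi_v$ has an embedding
$\theta$ in the space of square-integrable automorphic forms on $G$, see
\cite{GRS1} and \cite{Ga1,GS1}.

Over function fields Gurevich and Kazhdan \cite{GK}, refining \cite{KP}, write
the functional $\phi\mapsto\theta(\phi)(1)$ as sums over rational points plus
boundary terms. Their model is the theta series of Weil. The arithmetic use of
that series rests on two identities: the Siegel--Weil formula and the Rallis
inner product formula. We prove analogues of both for $E_8$. The boundary terms
supply the Eisenstein series in the first, and the sum over a cone supplies the
inner product in the second.

\subsection{Local theory}
Let $P=LV$ be the Heisenberg parabolic subgroup of $G$ and $Z$ the center of
$V$. As in \cite{GK}, there is a map $\iota$ from $\Pi_v$ to functions on a
$28$-dimensional cone $Y(F_v)$. We show that $\Pi_v$ has a unique invariant inner
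product such that
\begin{equation}\label{norm}
\int_{Z(F_v)}\la z\phi_1,\phi_2\ra\,dz=
\int_{Y(F_v)}\iota(\phi_1)(y)\ol{\iota(\phi_2)(y)}\,dy .
\end{equation}
For a non-trivial irreducible unitary representation $\pi_v$ of $G_2(F_v)$ put
$$\mI_v(\phi_1,\phi_2,f_1,f_2)=\int_{G_2(F_v)}
\la g\phi_1,\phi_2\ra\ol{\la gf_1,f_2\ra}\,dg,
\qquad \phi_i\in\Pi_v,\ f_i\in\pi_v .$$

\subsection{Global theory}
We write $[G']=G'(F)\bs G'(\A)$ and use Tamagawa measures.

\subsubsection{The Weil representation}
For a classical dual pair, the Petersson product of two theta lifts is a
regularized product of integrals of the form $\mI_v$, see \cite{Ra,Li,GQT}. The
proof views a product of two theta series as one theta series on a doubled
symplectic space. No such doubling is available for $E_8$.

\subsubsection{Main Theorem: the inner product formula}
Normalize $\theta$ so that the Fourier coefficients of $\theta(\phi)$ along $V$
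are the values of $\iota(\phi)$. Give $\Pi$ the product of the inner products
(\ref{norm}). For an irreducible cuspidal representation $\pi$ of $G_2(\A)$ and
$f\in\pi$ put
$$\theta(\phi,f)(h)=\int_{[G_2]}\theta(\phi)(gh)\ol{f(g)}\,dg,\qquad h\in H(\A).$$
We say that $\pi$ is {\sl of Rallis--Schiffmann type} if it has a non-zero period
over the stabilizer of an anisotropic vector in the seven-dimensional
representation $V_7$. Such $\pi$ come from $\widetilde{SL}_2$ and are not
tempered, see \cite{GuS2}. We denote by $L(s,\pi)$ the standard $L$-function, of
degree seven.

\begin{Thm}\label{main}
The lifts $\theta(\phi,f)$ are square-integrable on $[H]$. In the split case
assume further that $\pi$ is not of Rallis--Schiffmann type. Then for all
factorizable $\phi_i\in\Pi$ and $f_i\in\pi$
\begin{equation}\label{RIP}
\la\theta(\phi_1,f_1),\theta(\phi_2,f_2)\ra=
\int_{G_2(\A)}\la g\phi_1,\phi_2\ra\ol{\la gf_1,f_2\ra}\,dg .
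\end{equation}
The integral converges absolutely. For a large finite set of places $S$ it equals
$$\frac{L^S(3,\pi)}{\zeta^S(2)\zeta^S(6)^2\zeta^S(8)\zeta^S(12)}
\prod_{v\in S}\mI_v(\phi_{1,v},\phi_{2,v},f_{1,v},f_{2,v}).$$
\end{Thm}

\begin{Cor}\label{nonvan}
Let $\pi$ be as in (\ref{RIP}). In the split case its lift is non-zero. In the
quaternionic case its lift is non-zero if and only if $\mI_\infty\ne0$. This
holds if $H(\R)$ is compact and $\pi_\infty$ is a quaternionic discrete series of
any weight $\ell\ge4$.
\end{Cor}

For the split case compare \cite{GRS2}. For even $\ell\ge6$ the last assertion
is due to Pollack \cite{P3}.

\subsubsection{The Siegel--Weil formula}
An \'etale cubic subalgebra $E\subset J$ gives a second dual pair $G_E\times H_E$,
of type $D_4\times D_4$, with $G_2\subset G_E$ and $H_E\subset H$. In general
$\theta(\phi)$ is not integrable over $[H_E]$. Theorem \ref{SW} states that
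$$\int_{[H_E]}\big(\theta(\phi)(gh)-\theta(\phi)(h)\big)dh=
\sum_Q\big(\mE_Q(\phi,g)-\mE_Q(\phi,1)\big).$$
Here $\mE_Q$ is the constant Laurent coefficient of a degenerate Eisenstein series
on $G_E$ at its rightmost pole. There is one term for the Heisenberg parabolic
subgroup and one for each homomorphism $E\to F$. We prove that the difference of
the two sides is integrable and harmonic for one Hecke operator, and therefore
constant.

The terms attached to the homomorphisms $E\to F$ are the reason for the
hypothesis in Theorem \ref{main}. We do not evaluate their contribution for $\pi$
of Rallis--Schiffmann type.

\begin{Remark}\rm
Exceptional Siegel--Weil formulas begin with Gan \cite{Ga2}. The closest earlier
result is that of Pollack \cite{P2}, for compact $H_E(\R)$. In \cite{P3} he uses
it to prove the non-vanishing result mentioned above. The see-saw of
$G_2\times H$ and $G_E\times H_E$ is used locally in \cite{GS2}, and it leads to
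the Rankin--Selberg integral of Gurevich and Segal \cite{GuS1,Se}. Shan \cite{Sh}
computes analogous periods for $PGL_2\times F_4$. The idea of finding the norm of
a lift by lifting it back and comparing Fourier coefficients is classical, see
\cite{KZ}.
\end{Remark}

\subsection{Outline of the paper}
Section 2 contains notation and facts on $G_2$. In Section 3 we prove
(\ref{norm}) and an identity of Hecke operators. Section 4 treats the Fourier
coefficients and the growth of $\theta$. The Siegel--Weil formula is proved in
Section 5, Theorem \ref{main} in Section 6, and Corollary \ref{nonvan} in
Section 7.

\section{Preliminaries}

\subsection{The field $F$}
Fix a non-trivial character $\psi$ of $F\bs\A$. Local measures are defined by
rational volume forms and the self-dual measures on the $F_v$. Thus $[G']$ has
volume one if $G'$ is unipotent, or semisimple and simply connected.
Representations at archimedean places are smooth Fr\'echet representations of
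moderate growth, and automorphic forms need not be $K$-finite. Exponents and
induction are unnormalized. We put
$\varphi^{U,\chi}(g)=\int_{[U]}\varphi(ug)\ol{\chi(u)}du$. The letter $B$ denotes
a large constant, which may change from line to line.

\subsection{Group notation}
A cubic norm structure $A$ defines a Lie algebra $\mg(A)$, graded in degrees
$-2,\dots,2$, see \cite{P1}. The part of degree two is a line $Fe$. The part of
degree one is $W_A=F\oplus A\oplus A\oplus F$, with the symplectic form given by
$[w,w']=(w,w')e$. The inclusions $F\subset E\subset J$ give
$G_2\subset G_E\subset G$. The group $G_E$ is quasi-split, $H_E$ is the pointwise
stabilizer of $E$ in $H$, and both are simply connected. Over $\bar F$ their
roots form a subsystem $D_4+D_4$ of $E_8$.

The group $P$ stabilizes $Fe$ and acts on it by a character $\omega$. One has
$V/Z=W_J$, and $y\in W_J$ defines the character $\psi_y(w)=\psi((w,y))$ of $V$.
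Let $\Omega$ be the $G$-orbit of $e$ and $Y=\Omega\cap W_J$. The group $[L,L]$
acts transitively on $Y(F)$ and on each $Y(F_v)$. It preserves a volume form
$dy$, homogeneous of degree $18$.

Write $P\cap G_2=MN$, where $M=GL_2$, $\omega|_M=\det$ and $N/Z=W_F$. Let
$T'\simeq\mathbb G_m$ be the center of $M$. If $J_0$ is the space of traceless
elements, then
$$\mg(J)=\mg(F)\oplus\operatorname{Lie}(H)\oplus (V_7\otimes J_0),\qquad
W_J=W_F\oplus (F^2\otimes J_0).$$
For $g\in G_2(F_v)$, let $\|g\|$ be its norm on $V_7$.

\subsection{The fibers $Y_c$}\label{fibers}
Elements $c\in W_F$ are binary cubic forms. We call $c$ {\sl non-degenerate} if
it has distinct roots. For a function $\varphi$ on $[G_2]$ we write
$\varphi^c=\varphi^{N,\psi_c}$.

Let $c$ be non-degenerate and let $Y_c$ be the fiber over $c$ of the projection
$Y\to W_F$. It is closed in $W_J$. The projection is $M$-equivariant and the
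orbit of $c$ is open, so the projection is smooth along $Y_c$. We give $Y_c$ the
quotient volume form.

After translation by $M(F)$, the points of $Y_c$ are the
$y=(1,x,x^\#,n_J(x))$, where $x\in J$ has a given separable characteristic
polynomial. Hence $Y_c$ is a homogeneous space of $H$. For $y\in Y_c(F)$ and
$E=F[x]$, the stabilizer of $y$ is $H_E$, and $y\in W_E$. By the Hasse principle
for simply connected groups and for their homogeneous spaces with simply connected
stabilizers \cite{Bo},
\begin{equation}\label{hasse}
H(F)\bs Y_c(F)=H(\A)\bs Y_c(\A),
\end{equation}
and this set is finite.

The two components of $y$ in $J_0$ are linearly independent. So an element of
$G_2$ preserving the line $Fy$ acts on $F^2\subset V_7$ by a scalar, and lies in
$T'N$. It follows that the stabilizer of $Fy$ is $T'N_c$, where $N_c$ is the
kernel of $(\cdot,c)$ on $N$. This group has dimension $5$. Hence the orbit of
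$Fy$ is open in the $9$-dimensional variety $G_E/(P\cap G_E)$.

\subsection{Weights}
We label the roots of $E_8$ as in Bourbaki, and identify weights with coweights
by the form for which roots have norm $2$. The dominant conjugate of $x$ is
denoted by $x^+$. Let $d_j$ be the distance from the node $4$ to the node $j$.
Put
$$\mu_i=\omega_4+\sum_j d_j\alpha_j,\qquad m(x)=\max_i\la\mu_i,x^+\ra,$$
where $j$ runs over the path from $4$ to $i$. Then
$\mu_i=(d_i+1)\omega_i-d_i\omega_{i'}$, where $i'$ is the next node outwards, if
there is one. In particular $\mu_8=5\omega_8$, $\mu_1=3\omega_1$ and
$\mu_2=2\omega_2$. In the basis of simple roots
$\omega_4=(10,15,20,30,24,18,12,6)$.

The positive chamber of $G_2$ is conjugate to the cone spanned by
$\omega_8,\omega_7$. For $x=a\omega_8+b\omega_7$ in this cone
\begin{equation}\label{G2ch}
\log\|\exp x\|=a+2b,\qquad \rho_{G_2}(x)=3a+5b,\qquad \la\omega_4,x\ra=6a+12b .
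\end{equation}
The chamber of $F_4$ is conjugate to the cone spanned by
$\omega_8,\omega_7,\omega_6,\omega_1$. The group $G_2$ then lies in the Levi
subgroup of type $D_4$ with the nodes $2,3,4,5$. On these four vectors
\begin{equation}\label{F4ch}
\omega_4=(6,12,18,10),\qquad \rho_{F_4}=(8,15,21,11).
\end{equation}

\begin{Lem}\label{convex}
Let $\delta$ be the sum of the positive roots of $D_4+D_4$. On the closed positive
chamber of this system $m\le\delta$, with equality only on its eight edges.
\end{Lem}
\begin{proof}
The function $m$ is the maximum of the linear forms in the Weyl orbits of
$5\omega_8$, $3\omega_1$ and $2\omega_2$. Two edges are spanned by roots, which
are conjugate to $\omega_8$. There $\delta=10$, and the maxima over the three
orbits are $10,6,6$. Six edges are spanned by doubled minuscule coweights, which
are conjugate to $\omega_1$. There $\delta=12$, and the maxima are $10,12,10$. In
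both cases only the form proportional to the edge attains $\delta$. So each linear
form is at most $\delta$ on all edges, and equals $\delta$ on at most one.
\end{proof}

\subsection{Growth of automorphic forms}\label{growth}
Let $\varphi$ be an automorphic form on a reductive group, and let $\mathfrak a$ be
the real cocharacter space of a split torus. We embed $\exp\mathfrak a$ at the
archimedean places. A unit vector $x_0\in\mathfrak a$ defines a parabolic subgroup
$P_{x_0}$. Write the constant term along it as $\sum_{r\in\R}\varphi_r$, where
$\varphi_r$ collects the central exponents $\nu$ with $\la\re\nu,x_0\ra=r$.

We use the approximation by constant terms \cite[I.2, I.3]{MW} in the following
form. For every $\epsilon>0$ there is a conical neighborhood of $x_0$ on which
\begin{equation}\label{approx}
\varphi_r(\exp(x)k)\ll e^{(r+\epsilon)|x|},\qquad
\Big(\varphi-\sum_r\varphi_r\Big)(\exp(x)k)\ll1,
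\end{equation}
uniformly for $k$ in a compact set. A Siegel set is contained in
$\exp(\mathfrak a^+)$ times a compact set, and its measure is bounded by
$e^{-2\rho(x)}dx$. The set of directions is compact, so integrability may be
checked near each direction separately.

\subsection{Cusp forms on $G_2$}
Let $\pi$ be cuspidal. Each $\pi_v$ is unitary and non-trivial. We use two known
consequences. By \cite{Oh}, for every finite $S$ there are $\kappa>0$ and a Sobolev
norm $\nu$ such that
\begin{equation}\label{gap}
|\la gf_1,f_2\ra|\le\nu(f_1)\nu(f_2)\|g\|^{-\kappa},\qquad g\in G_2(F_S).
\end{equation}
By the description of the spherical unitary dual \cite{Mu}, the Satake parameter
$t_v$ of an unramified $\pi_v$ satisfies
\begin{equation}\label{satake}
q_v^{-1}\le|z|\le q_v\quad\text{for each eigenvalue $z$ of $t_v$ on $\C^7$.}
\end{equation}

For $m\in GL_2(F_v)$ let $a_1\le a_2$ be the absolute values of the diagonal
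entries in its Cartan decomposition.

\begin{Lem}\label{decay}
Let $f\in\pi$ and let $S$ be finite. There is $\epsilon\in(0,1/4)$ such that, for
$m\in M(F_S)$ and $k$ in a compact subset of $G_2(F_S)$,
$$f^c(mk)\ll\prod_{v\in S}a_2^{\epsilon}(1+a_2)^{1/4}(a_2/a_1)^{1/4}.$$
\end{Lem}
\begin{proof}
We use the thickening argument of \cite{KM}, and we may enlarge $S$. Let
$g\in G_2(F_S)$, and let $t\in T'(F_S)$ have all $|t_v|\le1$. The number $f^c(tg)$
is the integral of $\pi(tg)f$ against a fixed compactly supported smooth density on
$N(F_S)$. Thicken this density by an $\eta$-neighborhood of $1$ in the opposite
parabolic subgroup. Conjugation by $t^{-1}$ does not expand the neighborhood, so
the error is $O(\eta\|g\|^B)$. By strong approximation and (\ref{gap}), the
thickened integral is $O(\eta^{-B}\|g\|^B|t|^\kappa)$.

Taking for $\eta$ a small power of $|t|$ gives
$f^c(tg)\ll|t|^{\kappa'}\|g\|^B$ with $\kappa'>0$. Write $mk=tg$ with
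$|t_v|\asymp\min(a_2,1)$. Then $\|g_v\|\ll(1+a_2)a_2/a_1$. Since $f$ is bounded, we
may raise the resulting bound to any small positive power.
\end{proof}

\begin{Lem}\label{degenerate}
Let $\varphi$ be a smooth function of moderate growth on $[G_2]$ such that
$\varphi^c=0$ for all non-degenerate $c$. Then $\varphi$ is orthogonal to $\pi$.
\end{Lem}
\begin{proof}
Let $\alpha,\beta$ be the short and the long simple root, and put
$\gamma=2\alpha+\beta$. Write characters of $N$ as $(c_0,c_1,c_2,c_3)$, where $c_i$
gives the restriction to the root subgroup $U_{i\alpha+\beta}$.

We use Fourier--Jacobi coefficients, as in \cite{JLS}. Suppose that a subgroup
$SL_2$ normalizes a unipotent group $U$ with a Heisenberg quotient. Let
$(\Lambda,\chi)$ be a polarization in $U$, stable under a root subgroup $U'$ of
$SL_2$. The pairing of $\varphi$ with a theta series over $[U]$ unfolds to
\begin{equation}\label{FJ}
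g\mapsto\int_{\Lambda(\A)\bs U(\A)}\varphi^{\Lambda,\chi}(ug)\,
\ol{(ug\cdot\Phi)(0)}\,du ,
\end{equation}
where $\Phi$ lies in the Schr\"odinger model. If $\varphi^{\Lambda,\chi}$ is left
$U'(\A)$-invariant, then so is (\ref{FJ}). Since (\ref{FJ}) is also
$SL_2(F)$-invariant, it is then invariant under the subgroup of the metaplectic
cover generated by the two root subgroups.

First take the $SL_2$ of $\beta$, the radical $U$ of the other maximal parabolic
subgroup, $\Lambda=U\cap N$, and $\chi$ supported on $U_\gamma$ with parameter
$b\ne0$. Then
$\varphi^{\Lambda,\chi}=\sum_a\varphi^{(a,0,b,0)}=\varphi^{(0,0,b,0)}$ is
$U_\beta(\A)$-invariant. The cover is non-split, so (\ref{FJ}) is constant and
genuine, hence zero. This applies to all translates of $\varphi$. Thus
$\varphi^c=0$ unless $c$ has a triple root or is zero.

Next take the $SL_2$ of $\gamma$, the Heisenberg group with center $U_\beta$,
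$\Lambda=U_\beta U_{\alpha+\beta}U_{3\alpha+2\beta}$, and $\chi$ supported on
$U_\beta$. Now
$$\lambda:=\varphi^{\Lambda,\chi}=\sum_{a,b}\varphi^{(1,0,a,b)}=\varphi^{(1,0,0,0)}$$
is $U_\gamma(\A)$-invariant. The cocharacter $\gamma^\vee$ has weights $-1,-3$ on
$\Lambda\bs U$. So the invariance of (\ref{FJ}) for all $\Phi$ gives
$\lambda(\gamma^\vee(t)g)=\pm|t|^2\lambda(g)$ for every idele $t$, with a sign
depending only on $t$. The function $\lambda$ is left invariant under $U_\alpha(F)$,
hence under its conjugates by all $\gamma^\vee(t)$, hence under $U_\alpha(\A)$.
Therefore $\lambda$ lies in a representation induced from the other maximal
parabolic subgroup, with normalized central character $\pm|t|^{-3}$.

Choose $v$ at which $\varphi$ and $\pi$ are unramified. Let $T$ be the spherical
Hecke operator with Satake transform
$\prod_{\gamma'}(\gamma'^\vee(t)^2-q_v^6)$, where $\gamma'$ runs over the short
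roots. It annihilates $\lambda$. So $T\varphi$ has no non-trivial Fourier coefficient
along $U_\beta$. It is therefore left $U_\beta(\A)$-invariant, and hence constant.
By (\ref{satake}) one has $|\gamma'^\vee(t_v)|\le q_v^2$, so the adjoint of $T$ is
non-zero on the spherical vector of $\pi_v$. The lemma follows.
\end{proof}

\section{Minimal representations}

\subsection{Jacquet modules}\label{jacquet}
At a finite place $G$ is split. We use the following facts, see
\cite[Sections 3 and 7]{GK} and \cite{Sa}.
\begin{itemize}
\item The exponents of $\Pi_v$ along a Borel subgroup are the $|\mu_i|$. The exponent
$|\mu_4|$ occurs twice and the others once.
\item The module $(\Pi_v)_V$ is the sum of $|\omega|^5$ and an unramified twist of the
minimal representation of $E_7$.
\item For $y\ne0$ the space $\Hom_{V(F_v)}(\Pi_v,\psi_y)$ has dimension one if $y\in Y$,
and is zero otherwise.
\end{itemize}
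At an archimedean place $\Pi_v$ is annihilated by the Joseph ideal \cite{KS,GS1}. It is
spherical in the split case. In the quaternionic case its minimal $K$-type is the
representation $\operatorname{Sym}^8\boxtimes1$ of $SU_2\times E_7$.

\begin{Lem}\label{unique}
Let $v$ be archimedean and $y\neq0$. Then $\Hom_{V(F_v)}(\Pi_v,\psi_y)$ has dimension at
most one, and is zero for $y\notin Y$.
\end{Lem}
\begin{proof}
Let $\mg$ be a simple factor of the complexified Lie algebra. The ideal of the closure
of the minimal orbit is generated by the quadrics in
$V(\omega_1)\oplus\C\subset S^2\mg$. The symmetrizations $\sigma(q)$ of the elements
$q\in V(\omega_1)$ lie in the Joseph ideal. Let $\xi\in\mg^*$ be $d\psi_y$ in degree one
and zero in the other degrees, and let $\lambda\ne0$ be a functional as in the lemma.

If $q$ has degree two for the grading of $\mg$, then
$0=\lambda\circ\sigma(q)=q(\xi)\lambda$. Quadrics of other degrees vanish at $\xi$.
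Hence $y\in Y$.

If $q$ has degree one, then $\lambda\circ\sigma(q)=\lambda\circ(dq(\xi)+c_q)$, with a
constant $c_q$ independent of $\lambda$. The differentials of all the quadrics span the
conormal space of the orbit at $\xi$, which is the centralizer of $\xi$. So the
centralizer of $\xi$ in $\operatorname{Lie}(L)$ acts on all $\lambda$ by one and the same
character.

Suppose that $G(F_v)$ is split, and take $\psi_y$ supported on $\alpha_8$. This centralizer
contains the positive root spaces of $L$ and the subspace $\ker\alpha_8$ of the Cartan
subalgebra. Let $\phi^0$ be spherical. By the Iwasawa decomposition, $\lambda$ is determined
by the function $t\mapsto\lambda(\alpha_8^\vee(t)\phi^0)$ on $\R_{>0}$. The Casimir operator
gives a Bessel equation for this function, and its solutions of moderate growth form a line.

In the quaternionic case $\lambda$ is determined by its generalized Whittaker function on the
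minimal $K$-type. This function has moderate growth and is killed by the Schmid operator. By
the main theorem of \cite{P1} it is unique up to a scalar.
\end{proof}

\subsection{The map $\iota$}
The representation $\Pi_v$ embeds in the representation induced from the character
$|\omega|^5$ of $P$. We regard it as a space of smooth functions on $\Omega(F_v)$, homogeneous
of degree $-5$. For any smooth $\phi$ of degree $-s$, with $\re s>1$, put
$$\iota(\phi)(y)=\int_{F_v}\phi(y+re)\psi(r)\,dr,\qquad y\in Y(F_v).$$
For $u\in V$ and $l\in L$ one has
\begin{equation}\label{action}
\iota(u\phi)(y)=\psi_y(u)\iota(\phi)(y),\qquad
\iota(l\phi)(y)=|\omega(l)|^s\iota(\phi)(\omega(l)l^{-1}y).
\end{equation}
Homogeneity and integration by parts give, for every $B$,
\begin{equation}\label{iotabound}
\iota(\phi)(y)\ll\|y\|^{1-\re s}(1+\|y\|)^{-B}.
\end{equation}
At finite places the support is bounded. The map $\iota$ is non-zero on $\Pi_v$, by Fourier
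inversion. For almost all $v$ we take $\phi_v^0=\zeta_v(5)\|\cdot\|^{-5}$ as the spherical
vector. Then $\iota(\phi_v^0)$ is supported on integral vectors and equals $1$ on primitive
ones, as in \cite{GK}.

\subsection{The inner product}
We use the standard bound $C(1+|x|)^Be^{\la\re\nu-\rho,x\ra}$ for a zonal spherical function
at $\exp x$, where $x$ and the real part of the parameter $\nu$ are dominant. At a finite place
$e$ is replaced by $q_v$, and $C,B$ do not depend on $v$.

\begin{Lem}\label{coeff}
For every $\eta>0$ there is a continuous seminorm $\nu$ on $\Pi_v$ such that
$|\la g\phi_1,\phi_2\ra|\le\nu(\phi_1)\nu(\phi_2)\|g\|^{-6+\eta}$ for $g\in G_2(F_v)$.
\end{Lem}
\begin{proof}
Since $\Pi_v$ is unitary, it is a quotient of the dual of the representation induced from
$|\omega|^5$. So its matrix coefficients are dominated by the zonal spherical function with
parameter $\rho-\mu_8$. For split $G(F_v)$ this parameter is conjugate to the dominant weight
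$\rho-\omega_4$. For quaternionic $G(\R)$ it is conjugate, by the reflections in $\alpha_8$ and
$\alpha_7$, to the restriction of $\rho-\mu_6$. This restriction is dominant: its products with
the restricted roots $\alpha_8,\alpha_7,\alpha_6,\alpha_1$ are $1,3,1,4$. On the chamber of
$G_2$ one has $\mu_6=\omega_4$. Now apply (\ref{G2ch}).
\end{proof}

By (\ref{G2ch}), $\|g\|^{-3}$ is dominated by the Harish-Chandra function of $G_2$. Also
$\|nm\|\ge\|m\|$ for $n\in N$ and $m\in M$. Harish-Chandra's estimate for integrals over $N$
therefore gives, for small $\eta>0$,
\begin{equation}\label{HC}
\int_{N(F_v)}\|nm\|^{-6+\eta}dn\ll(a_1a_2)^{3/2}(a_1/a_2)^{1/2}\|m\|^{-3+3\eta},
\end{equation}
where $\|m\|\asymp\max(a_2,1/a_1,a_2/a_1)$.

\begin{Prop}\label{inner}
There is a unique invariant inner product on $\Pi_v$ satisfying (\ref{norm}). For
non-degenerate $c$ it satisfies
\begin{equation}\label{fiber}
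\int_{N(F_v)}\la n\phi_1,\phi_2\ra\ol{\psi_c(n)}\,dn=
\int_{Y_c(F_v)}\iota(\phi_1)(y)\ol{\iota(\phi_2)(y)}\,dy .
\end{equation}
\end{Prop}
\begin{proof}
Start with any invariant inner product, and let $b(\phi_1,\phi_2)$ be the left side of
(\ref{norm}). It converges by Lemma \ref{coeff}. It is positive semi-definite, since it is the
integral of a positive definite function, and $b(l\phi_1,l\phi_2)=|\omega(l)|b(\phi_1,\phi_2)$.

The form $b$ is non-zero. Indeed, let $\phi_1$ be the image of a section of the dual induced
representation that is supported in the open cell and given there by
$a\in C_c^\infty(V(F_v))$. Up to a constant,
$\la\phi_1,\phi_2\ra=\int_Va(u)\ol{\phi_2(ue')}du$, where $e'$ is a lowest root vector. So
$b=0$ would imply $\int_Z\phi(ze')dz=0$ for all $\phi\in\Pi_v$. This is false if $\Pi_v$
contains the positive spherical function. In the quaternionic case the integral is the
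standard intertwining operator for the $SL_2$ of the highest root, at the exponent $|t|^5$. It
is non-zero on the $SO_2$-invariant vector. This vector occurs in the restriction of $\Pi_v$ to
$SL_2$: the function $\phi$ of the minimal $K$-type that is fixed by $SO_2$ takes at $e$ a
non-zero multiple of the value at $0$ of the Legendre polynomial of degree four.

After a twist by $|\omega|^{-1/2}$, the completion of $\Pi_v$ for $b$ is a unitary
representation of $L\ltimes W_J$. It has no non-zero $W_J$-fixed vectors, because
$b(w\phi,\phi)\to0$ as $w\to\infty$ in $W_F$. The group $L(F_v)$ has finitely many orbits in
$W_J(F_v)$. By Mackey theory the representation is a finite sum, over non-zero orbits, of
representations induced from Hilbert spaces $\mathcal H_y$ on which $V$ acts by $\psi_y$.

Evaluation at the identity is continuous on the smooth vectors of an induced representation
\cite{Po}. It gives equivariant maps $\Pi_v\to\mathcal H_y$ with dense image. By Section
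\ref{jacquet} and Lemma \ref{unique}, only the orbit $Y$ occurs, and evaluation is a multiple
of $\phi\mapsto\iota(\phi)(y)$. Thus $b$ is a positive multiple of the right side of
(\ref{norm}), and we rescale.

By (\ref{norm}) and (\ref{action}), the function $w\mapsto b(w\phi_1,\phi_2)$ on $W_F(F_v)$ is
the Fourier transform of the push-forward of $\iota(\phi_1)\ol{\iota(\phi_2)}dy$ to $W_F$. It
is integrable by (\ref{HC}). Near $c$ the push-forward has a continuous density, given by
integration over the fibers. Fourier inversion gives (\ref{fiber}).
\end{proof}

For $\phi^0_v$, the right side of (\ref{norm}) is $1+O(q_v^{-2})$. So is the integral over $Z$
of the zonal spherical function. Hence $\prod_v\la\phi_v^0,\phi_v^0\ra$ converges, and the
inner product on $\Pi$ is defined.

\subsection{An identity of Hecke operators}
Let $v$ be finite, with uniformizer $\varpi$ and residue field $k$, and put $K=G(\mO_v)$.
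Assume that $G_EH_E$ contains a split maximal torus of $G$ defined over $\mO_v$. By the
Chebotarev theorem this holds for infinitely many $v$. Let $T_1$ be the spherical Hecke operator
of $G_E(F_v)$ given by the double coset of $\alpha^\vee(\varpi)$, where $\alpha$ is a root. Let
$T_2$ be the same operator for $H_E(F_v)$. They have the same degree $d$. For dual pairs
containing $G_2$, identities of the following kind are in \cite{SaW}.

\begin{Prop}\label{hecke}
One has $T_1\phi_v^0=T_2\phi_v^0$.
\end{Prop}
\begin{proof}
Let $\mathcal X$ be the set of lines in $\Omega(k)$. Let $\mathcal X_1,\mathcal X_2$ be the
corresponding subsets for $G_E$ and $H_E$. Then $\mathcal X=K/\mathcal P$, where the parahoric
subgroup $\mathcal P$ stabilizes the root line of $-\alpha$.

The intersection of $K$ with its conjugate by $\alpha^\vee(\varpi)$ has index $q_v$ in
$\mathcal P$. The root elements $e_\alpha(\varpi r)$, $r\in k$, are coset representatives. So the
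vector $\sum_re_\alpha(\varpi r)\alpha^\vee(\varpi)\phi_v^0$ is fixed by $\mathcal P$, and defines
a $K$-map $A:\C[\mathcal X]\to\Pi_v$. The same representatives serve in $G_E$ and, after
conjugation, in $H_E$. Hence $T_i\phi_v^0=A(1_{\mathcal X_i})$.

Vectors in the image of $A$ are fixed by the first congruence subgroup. They are determined by
their values at primitive points of $\Omega(\mO_v)$, and these values define functions on
$\mathcal X$. So we may regard $A$ as a $K$-endomorphism of $\C[\mathcal X]$.

The representation $\C[\mathcal X]$ is multiplicity free, since the relative position of two
points is given by the inner product of two roots and is symmetric. Each constituent has a
$\mathcal P$-fixed vector, while
$$\dim\Pi_v^{\mathcal P}=\dim\big((\Pi_v)_V\big)^{L(\mO_v)}=2.$$
Also $A(1)\ne0$, by positivity. Therefore, on functions of sum zero, $A$ is a multiple of an
orthogonal projection. The function $\chi=1_{\mathcal X_1}-1_{\mathcal X_2}$ has sum zero. So it
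suffices to show that $A\chi$ vanishes on the support of $\chi$.

Restrict functions on $\Omega$ to the minimal orbit of $G_E$. The group $H_E$ fixes this orbit
pointwise, so $T_2\phi_v^0$ restricts to $d\phi_v^0$. Degree $-5$ corresponds to the modular
character of the Heisenberg parabolic subgroup of $D_4$. The representation induced from this
character has the trivial representation as its spherical quotient. So $T_1\phi_v^0$ also
restricts to $d\phi_v^0$. Thus $A\chi$ vanishes on $\mathcal X_1$, and by symmetry on
$\mathcal X_2$.
\end{proof}

\section{The global model}

\subsection{The boundary terms}
Let $x_0$ be a direction in a split torus of $G$, and let $\theta_r(\phi)$ be the components of
the constant term defined in Section \ref{growth}.

\begin{Lem}\label{boundary}
\begin{enumerate}
\item $\theta_r=0$ unless $r=\la\mu_i,x_0^+\ra$ for some $i$.
\item Let $x_0^+$ be proportional to $\omega_i$, where $i=8$ or $1$, and let $r=m(x_0)$. Then
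$\theta_r(\phi)(g)=p_{x_0}(g\phi)$, where $p_{x_0}\in\Hom_{P_{x_0}(\A)}(\Pi,|\mu_i|)$. In the
quaternionic case $p_{x_0}=0$ for $i=1$.
\item Let $x_0$ be a direction in $H$, and let $r>\la\omega_4,x_0^+\ra$. Then $\theta_r(\phi)$ is
left $G_2(\A)$-invariant.
\end{enumerate}
\end{Lem}
\begin{proof}
Restrict $\theta_r(\phi)$ to the Levi subgroup $L_0$ of $P_{x_0}$. At each finite place the
resulting map factors through the summand of the Jacquet module whose exponents are the $\mu_i$
with $\la\mu_i,x_0^+\ra=r$. This gives (1).

In (2) the summand is the character $|\mu_i|$, and $L_0(F)L_0(\A_{\rm fin})$ is dense in
$L_0(\A)$. In the quaternionic case with $i=1$, the derived group of $L_0(\R)$ is
$\operatorname{Spin}(11,3)$. Its maximal compact subgroup projects onto the factor $SU_2$, so it
fixes no vector in the minimal $K$-type. Thus $\Pi_\infty$ does not embed in a representation
induced from a character of $P_{x_0}$.

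In (3), let $G'$ be the simple factor of $L_0$ over $F_v$ that contains the node $4$. It contains
$G_2$. If $\la\mu_i,x_0^+\ra>\la\omega_4,x_0^+\ra$, then the path from $4$ to $i$ leaves the diagram
of $G'$. So $\mu_i$ vanishes on the coroots of $G'$. Hence $G'(F_v)$ acts trivially on every
subquotient of the summand and, being perfect, on the summand itself. Strong approximation for
$G_2$ completes the proof.
\end{proof}

\subsection{Fourier coefficients}
Let $p$ be the functional of part (2) for the subgroup $P$. It is the counterpart of the boundary
term $p_Y\circ\iota$ of \cite{GK}. We regard $\phi\in\Pi$ as a function on $\Omega(\A)$ by
$\phi(g^{-1}e)=p(g\phi)$, and define $\iota(\phi)$ by the adelic integral.

\begin{Prop}\label{fourier}
For $y\in Y(F)$ one has $\theta(\phi)^{V,\psi_y}(1)=\iota(\phi)(y)$. For non-degenerate $c$ and
$h\in H(\A)$ one has
\begin{equation}\label{Ncoeff}
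\theta(\phi)^{N,\psi_c}(h)=\sum_{y\in Y_c(F)}\iota(\phi)(h^{-1}y).
\end{equation}
\end{Prop}
\begin{proof}
We may assume that $\psi_y$ is supported on $\alpha_8$. Let $U$ be the radical of the maximal
parabolic subgroup of the node $7$. The group $U\cap L$ lies in the derived group of the stabilizer
of $y$. So it acts trivially on the one-dimensional spaces $(\Pi_v)_{V,\psi_y}$. Hence our
coefficient is the Whittaker coefficient of the restriction $\varphi$ of $\theta(\phi)^{U,1}$ to
the $SL_2$ of $\alpha_8$.

The exponents $\la\mu_i,\alpha_8\ra$ are $5$ for $i=8$, and $-3$ or $0$ otherwise. So the difference
between $\varphi$ and the convergent Eisenstein series $\sum_\gamma p(\gamma g\phi)$ on $SL_2$ is
square-integrable. The only unitary representation of $SL_2(F_v)$ with such exponents is the
trivial one, so the difference is constant. The Eisenstein series is a sum over the lines in
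$Fe\oplus Fy$, and its Whittaker coefficient unfolds to $\iota(\phi)(y)$.

The coefficients with $y\notin Y\cup\{0\}$ vanish by Section \ref{jacquet}. This gives
(\ref{Ncoeff}).
\end{proof}

The functional $p$ is non-zero. Otherwise the constant terms of $\theta$ along $Z$ and along $V$
would agree, and $\theta$ would be constant. At a spherical place the local embedding is unique up
to a scalar. So our realization of $\Pi$ is the tensor product of the local ones.

\subsection{Square-integrability}
Put $\theta^0(\phi)(g,h)=\theta(\phi)(gh)-\theta(\phi)(h)$.

\begin{Prop}\label{L2}
For $g\in G_2(\A)$ the function $\theta^0(\phi)(g,\cdot)$ lies in $L^2([H])$. Its norm has moderate
growth in $g$.
\end{Prop}
\begin{proof}
Let $g=\exp(x_1)k_1$ and $h=\exp(x_2)k_2$ lie in Siegel sets. Near a direction with $x_1=0$, the
components in Lemma \ref{boundary}(3) cancel in $\theta^0$. Away from such directions
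$|x_2|\ll|x_1|$. By (\ref{approx}) and moderate growth, for every $\epsilon>0$ there is $B$ with
$$\theta^0(\phi)(g,h)\ll e^{B|x_1|+\la\omega_4,x_2^+\ra+\epsilon|x_2|}.$$
Now apply (\ref{F4ch}).
\end{proof}

Cusp forms decrease rapidly and are orthogonal to constants. So $\theta$ may be replaced by
$\theta^0$ in the definition of $\theta(\phi,f)$. This proves the first assertion of Theorem
\ref{main}.

\section{Eisenstein series}

\subsection{The Siegel--Weil formula}
Let $Q$ run over the standard parabolic $F$-subgroups of $G_E$ that remain maximal over $\bar F$.
These are $P\cap G_E$ and one subgroup for each homomorphism $E\to F$. Each $Q$ is defined by a
direction $x_Q$ on one of the edges in Lemma \ref{convex}. Put $f_Q(g)=p_{x_Q}(g\phi)$. Since
$m(x_Q)=\delta(x_Q)$, the function $f_Q$ transforms under $Q(\A)$ by the modular character
$\delta_Q$.

Include $f_Q$ in a holomorphic family of sections. At $\delta_Q$ its Eisenstein series has at most a
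simple pole, with constant residue. Let $\mE_Q(\phi,g)$ be the constant Laurent coefficient. A change
of the family changes it by a constant.

\begin{Thm}\label{SW}
For $\phi\in\Pi$ and $g\in G_E(\A)$,
$$\int_{[H_E]}\theta^0(\phi)(g,h)\,dh=\sum_Q\big(\mE_Q(\phi,g)-\mE_Q(\phi,1)\big).$$
The integral of $|\theta^0(\phi)(g,h)|$ over $[H_E]$ is finite and has moderate growth in $g$. In the
quaternionic case only $Q=P\cap G_E$ contributes.
\end{Thm}

We first show that the Eisenstein series account for all the divergence.

\begin{Lem}\label{L1}
The function $R(g,h)=\theta^0(\phi)(g,h)-\sum_Q\mE_Q(\phi,g)$ is integrable on $[G_E]\times[H_E]$.
\end{Lem}
\begin{proof}
The form $\mE_Q$ is concentrated on the Borel subgroup of $G_E$. Its exponents are among the
$\rho+ww_Q\rho$. Here $w_Q$ is the longest element for the Levi subgroup of $Q$, and
$l(ww_Q)=l(w)+l(w_Q)$. The term $w=1$ of the constant term is $f_Q$.

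For a dominant $x\ne0$ one has $\la\rho+ww_Q\rho,x\ra\le\delta(x)$, with equality only if $ww_Q$ fixes
$x$. In that case both $w$ and $w_Q$ fix $x$, so $x$ is proportional to $x_Q$ and $w=1$. Thus, in each
direction $x$, all components of $\mE_Q$ have $r<\delta(x)$, except for $f_Q$ in the direction $x_Q$.

We now check that $R\ll e^{\delta(x)-\epsilon|x|}$ near each direction $x_0=(x_1,x_2)$ of the Siegel set,
for some $\epsilon>0$. We use (\ref{approx}) and Lemmas \ref{convex} and \ref{boundary}.
\begin{itemize}
\item If $x_0$ is not on one of the eight edges, then each of $\theta(\phi)(gh)$, $\theta(\phi)(h)$ and
$\mE_Q(\phi,g)$ satisfies the bound.
\item Suppose that $x_0$ is on an edge belonging to $H_E$. Then $p_{x_0}$ is $G_E(\A)$-invariant, so the
leading components of $\theta(\phi)(gh)$ and $\theta(\phi)(h)$ cancel.
\item Suppose that $x_0=x_Q$. Then $p_{x_0}$ is $H_E(\A)$-invariant, so the leading component of
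$\theta(\phi)(gh)$ is $f_Q(g)$. It cancels that of $\mE_Q$.
\end{itemize}
In the last two cases all remaining terms satisfy the bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{SW}]
The estimate near the directions with $x_1=0$, together with moderate growth elsewhere, gives
$\theta^0\ll e^{B|x_1|+\delta(x_2)-\epsilon|x_2|}$. This proves the assertion on convergence. The last
assertion follows from Lemma \ref{boundary}(2). It remains to show that the continuous integrable
function
$$D(g)=\int_{[H_E]}R(g,h)\,dh$$
is constant, since the left side of the formula vanishes at $g=1$.

Choose $v$ as in Proposition \ref{hecke} at which all data are unramified. Let $T_1$ act in the variable
$g$ and $T_2$ in the variable $h$. Then $T_1-T_2$ annihilates $\theta(\phi)(gh)$. Moreover
$(T_1-d)\mE_Q$ is a multiple of the residue, hence constant. So $(T_1-T_2)R$ does not depend on $g$.
Integration over $[H_E]$ shows that $(T_1-d)D$ is constant. Integration over $[G_E]$ shows that this
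constant is zero.

For every $a\in\C$ we get $|D-a|\le d^{-1}T_1|D-a|$. The two sides have the same integral, so they are
equal everywhere. Take $a=D(g)$ and evaluate at $g$. We find that $D(gg')=D(g)$ for all $g'$ in the double
coset defining $T_1$. This double coset generates $G_E(F_v)$. By strong approximation $D$ is constant.
\end{proof}

\subsection{The Rankin--Selberg integral}
Fix a non-degenerate $c$, its algebra $E$, and $y\in W_E$ as in Section \ref{fibers}. Let $\phi_s$ be a
holomorphic family of functions of degree $-s$ on the adelic minimal orbit of $G_E$. Its Eisenstein series
is $\mE(\phi_s,g)=\sum\phi_s(g^{-1}X)$, where the sum is over the rational lines $FX$ in the orbit. Put
$L(s,E)=\zeta_E(s)/\zeta(s)$. We recall the results of \cite{GuS1} for split $E$ and of \cite{Se} in
general. Our variable $s$ is $s+5/2$ in \cite{Se}.

\begin{Thm}[Gurevich--Segal, Segal]\label{RS}
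Let $f\in\pi$ and $\re s\gg0$.
\begin{enumerate}
\item Only the open $G_2$-orbit contributes to the integral of $\mE(\phi_s,\cdot)\bar f$, and
$$\int_{[G_2]}\mE(\phi_s,g)\ol{f(g)}\,dg=
\int_{N(\A)\bs G_2(\A)}\iota(g\phi_s)(y)\ol{f^c(g)}\,dg .$$
\item For almost all $v$, for $\phi_{s,v}=\|\cdot\|^{-s}$, and for every $f$ fixed by $G_2(\mO_v)$, the same
integral over $N(F_v)\bs G_2(F_v)$ equals
$$\operatorname{vol}(G_2(\mO_v))\,
\frac{L(s-2,\pi_v)}{\zeta_v(s)\zeta_v(2s-4)L_v(s-1,E)}\,\ol{f^c(1)} .$$
\end{enumerate}
\end{Thm}

The constant in (1) can be read off from Section \ref{fibers}. The stabilizer of $Fy$ is $T'N_c$, and $T'(F)$
acts simply transitively on the non-trivial characters of $[N/N_c]$. The remaining integral over
$N_c(\A)\bs N(\A)$ is the one defining $\iota$.

For a finite set $S$, a vector $\phi\in\otimes_{v\in S}\Pi_v$ and $y\in Y_c(F_S)$, put
$\phi_s=\phi\,\|\cdot\|^{5-s}$ and
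$$\mZ_S(s,y,\phi,f)=\int_{N(F_S)\bs G_2(F_S)}\iota(g\phi_s)(y)\ol{f^c(g)}\,dg .$$
We omit $s$ when $s=5$.

\begin{Lem}\label{conv}
This integral converges absolutely and locally uniformly for $\re s\ge5$. The integral of the absolute value
grows at most polynomially in $y$.
\end{Lem}
\begin{proof}
Write $g=mk$. At each place the measure is bounded by
\begin{equation}\label{measure}
(a_1a_2)^{-3}(a_2/a_1)\,d^\times a_1\,d^\times a_2 .
\end{equation}
The two components of $y$ in $J_0$ are independent at every point of the affine variety $Y_c$. Hence
$\|\det(m)m^{-1}y\|\gg a_2\|y\|^{-B}$. By (\ref{action}) and (\ref{iotabound}), the product of
$|\iota(g\phi_s)(y)|$ and the density (\ref{measure}) is
$$\ll\|y\|^{B'}a_1^{\re s-4}a_2^{-1}(1+a_2)^{-\re s}\le\|y\|^{B'}(a_1/a_2)(1+a_2)^{-5}.$$
This is integrable against the bound of Lemma \ref{decay}.
\end{proof}

\subsection{Periods of theta lifts}
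By (\ref{satake}) the Euler product $L^S(s-2,\pi)$ converges absolutely for $\re s>4$. For the spherical
vector $\phi_v^0$, the factor in Theorem \ref{RS}(2) at $s=5$ is
$$\kappa_v=\frac{L(3,\pi_v)}{\zeta_v(2)\zeta_v(6)^2L_v(4,E)} .$$

\begin{Prop}\label{period}
Let $\pi$ be as in (\ref{RIP}), and let $y\in Y_c(F)$ have stabilizer $H_E$. If $S$ is large in terms of $y$ and
$f$, then for every $\phi=\phi_S\otimes\bigotimes_{v\notin S}\phi_v^0$
$$\int_{[H_E]}\theta(\phi,f)(h)\,dh=\prod_{v\notin S}\kappa_v\cdot\mZ_S(y,\phi_S,f).$$
\end{Prop}
\begin{proof}
By Theorem \ref{SW} the left side converges absolutely and equals
$\sum_Q\int_{[G_2]}\mE_Q(\phi,g)\ol{f(g)}dg$. By Theorem \ref{RS}, Lemma \ref{conv} and analytic continuation,
the term with $Q=P\cap G_E$ is the right side.

The other terms occur only in the split case. For them $Q\bs G_E$ is a quadric in $\mathbb P(V_7\oplus F)$. The
group $G_2(F)$ has two orbits on its rational points. One stabilizer is parabolic, and the other is the stabilizer
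of an anisotropic vector in $V_7$. So the pairing of the Eisenstein series with $f$ unfolds to an integral of a
constant term of $f$ plus an integral of a period of $f$. Both vanish.
\end{proof}

\section{The inner product and Main Theorem}

\subsection{The local integrals}
By Lemma \ref{coeff}, (\ref{gap}) and (\ref{G2ch}), each $\mI_v$ converges absolutely and is continuous in its
arguments. Consider an unramified place and vectors of norm one. By (\ref{satake}) and the bound for spherical
functions, the double coset of $a\omega_8+b\omega_7$ contributes at most
$$C(1+a+b)^Bq_v^{(6a+10b)-(6a+12b)+(a+2b)-(3a+5b)}=C(1+a+b)^Bq_v^{-2a-5b}.$$
So the integral in (\ref{RIP}) converges absolutely. We denote it by $\mI$.

\begin{Prop}\label{local}
For finite $S$, non-degenerate $c$ and $f\in\pi$,
\begin{equation}\label{localeq}
\int_{G_2(F_S)}\la g\phi_1,\phi_2\ra\ol{f^c(g)}\,dg=
\int_{Y_c(F_S)}\mZ_S(y,\phi_1,f)\,\ol{\iota(\phi_2)(y)}\,dy,
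\end{equation}
and both sides converge absolutely.
\end{Prop}
\begin{proof}
The product of (\ref{HC}) and the density (\ref{measure}) is
$$a_1^{-2}a_2^{-1}\|m\|^{-3+3\eta}\ll(a_1/a_2)^{1-3\eta}a_2^{-3\eta}(1+a_2)^{-2}.$$
For small $\eta$ this is integrable against the bound of Lemma \ref{decay}. So the left side converges. Integrate
first over $N(F_S)$ and apply (\ref{fiber}) to $g\phi_1$ and $\phi_2$. By Lemma \ref{conv} and (\ref{iotabound}) we
may then interchange the two remaining integrals.
\end{proof}

For almost all $v$ the set $Y_c(\mO_v)$ is one orbit of $H(\mO_v)$, by Lang's theorem and Hensel's lemma. Its
characteristic function is the restriction of $\iota(\phi_v^0)$. The orders of the finite groups of types $F_4$ and
$D_4$ give its volume as $L_v(4,E)/\zeta_v(8)\zeta_v(12)$. Put
$$\Lambda_v=\kappa_v\operatorname{vol}(Y_c(\mO_v))=
\frac{L(3,\pi_v)}{\zeta_v(2)\zeta_v(6)^2\zeta_v(8)\zeta_v(12)} .$$
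By Lemma \ref{degenerate} there are $f\in\pi$ and a non-degenerate $c$ with $f^c(1)\ne0$. Apply (\ref{localeq}) with
$S=\{v\}$ and $\phi_i=\phi_v^0$. The left side is $\ol{f^c(1)}$ times the unramified value of $\mI_v$. By Theorem
\ref{RS}(2) the right side is $\Lambda_v\ol{f^c(1)}$. So the unramified value is $\Lambda_v$ for almost all $v$. This
proves the last assertion of Theorem \ref{main}.

\subsection{Proof of (\ref{RIP})}
We represent each side by a function on $[G_2]$ and compare Fourier coefficients. By the Dixmier--Malliavin theorem
we may assume that $\phi_2=\Pi(a)\phi_2'$, where $a\in C_c^\infty(G_2(\A))$ and $\phi_2'$ are factorizable.

Define
$$u(g)=\int_{[H]}\theta^0(\phi_2)(g,h)\,\ol{\theta(\phi_1,f_1)(h)}\,dh .$$
By Proposition \ref{L2} it is a smooth function of moderate growth, and $\la f_2,u\ra$ is the left side of (\ref{RIP}).

The functional $f_2\mapsto\mI(\phi_1,\phi_2',f_1,f_2)$ is a distribution vector of $\pi$. Applying $\pi(a)$ to it gives
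a smooth vector $u'\in\pi$, and $\la f_2,u'\ra$ is the right side of (\ref{RIP}). Translation of $\phi_2$ by $G_2(\A)$
translates $u'$, and translates $u$ up to a constant. By Lemma \ref{degenerate} it therefore suffices to prove
\begin{equation}\label{goal}
u^c(1)=u'^c(1)\quad\text{for all non-degenerate } c .
\end{equation}

Denote by $C_S$ the common value in (\ref{localeq}) for $f=f_1$ and the $S$-components of $\phi_1,\phi_2$. Let
$f_a\in\pi$ be the smooth vector such that $\la f,f_a\ra=(\pi(a)f)^c(1)$ for all $f$. Then
$\ol{u'^c(1)}=\mI(\phi_1,\phi_2',f_1,f_a)$. This is the limit of the corresponding integrals over $G_2(F_S)$. For large
$S$ these integrals equal $C_S$, by Fubini's theorem. Thus
\begin{equation}\label{uprime}
\ol{u'^c(1)}=\lim_SC_S .
\end{equation}

On the other hand, (\ref{Ncoeff}) gives
$$\ol{u^c(1)}=\sum_{y\in H(F)\bs Y_c(F)}\ \int_{H_y(\A)\bs H(\A)}
\ol{\iota(\phi_2)(h^{-1}y)}\int_{[H_y]}\theta(h\phi_1,f_1)(h')\,dh'\,dh,$$
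where $H_y$ is the stabilizer of $y$.

To justify the unfolding, consider $\nu(\phi)=\int_{[H_y]}|\theta(\phi,f_1)|$. It is finite by Theorem \ref{SW}. It is a
lower semicontinuous seminorm on the Fr\'echet space of vectors of a given level, hence it is continuous. The finite part
of $h^{-1}y$ is confined to a compact set. Since the orbit is closed, the archimedean part of $h$ can be chosen of size
polynomial in $h^{-1}y$. So $\nu(h\phi_1)$ grows polynomially, while $\iota(\phi_2)(h^{-1}y)$ decreases rapidly.

For large $S$ and $v\notin S$ we may take $h_v\in H(\mO_v)$. Proposition \ref{period} then evaluates the inner integral as
$\prod_{v\notin S}\kappa_v\cdot\mZ_S(h_S^{-1}y,\phi_{1,S},f_1)$. The quotient measure on $H_y(\A)\bs H(\A)$ is the measure
of $Y_c(\A)$, since both come from invariant rational volume forms. By (\ref{hasse}) the orbits fill $Y_c(\A)$ exactly
once. Hence
$$\ol{u^c(1)}=\prod_{v\notin S}\Lambda_v\cdot C_S .$$
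This also holds if $Y_c(F)$ is empty, since both sides are then zero. The product tends to $1$ as $S$ grows. Comparison with
(\ref{uprime}) gives (\ref{goal}). Theorem \ref{main} is proved. \qed

\section{Non-vanishing of theta lifts}

\begin{Prop}\label{localnonvan}
If $J$ is split over $F_v$, then $\mI_v\ne0$ for the component $\pi_v$ of any cuspidal $\pi$.
\end{Prop}
\begin{proof}
Choose $f\in\pi$ and a non-degenerate $c$ with $f^c(1)\ne0$. Since $J$ contains $M_3(F_v)$, there is a point
$y\in Y_c(F_v)$. By (\ref{action}), convolution along $V$ lets us take for $\iota(\phi_2)$ any bump function near $y$. If
$\mI_v=0$, then the left side of (\ref{localeq}) vanishes for $S=\{v\}$, by the argument for (\ref{uprime}). So it suffices
to find $\phi\in\Pi_v$ with $\mZ_{\{v\}}(y,\phi,f)\ne0$.

This integral is a continuous functional of the restriction of $\phi$ to the minimal orbit of $G_E$. The restrictions are
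dense in the representation induced from $\delta_Q$, where $Q=P\cap G_E$, because the spherical vector is cyclic there. So we
may use any section that is compactly supported in the open $G_2$-orbit. For such a section the integral equals
$$\int_{T'N_c\bs G_2}\phi(g^{-1}y)\int_{T'}\ol{f^c(tg)}\,d^\times t\,dg,$$
with all groups taken over $F_v$. The inner integral converges by Lemma \ref{decay} and by rapid decrease for large $t$. For
$g\in N$ it is the Fourier transform, at $(g,c)$, of the non-zero integrable function $|t|^{-1}\ol{f^c(t)}$. Hence it is not
identically zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nonvan}]
The Euler product in Theorem \ref{main} converges absolutely. So the lift is non-zero exactly when all the $\mI_v$ are
non-zero. Proposition \ref{localnonvan} covers every place except the real place in the quaternionic case.

If $H(\R)$ is compact, then by \cite{HPS} the restriction of $\Pi_\infty$ to $G_2(\R)$ contains each quaternionic discrete
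series of weight $\ell\ge4$ as a direct summand. For these representations $\mI_\infty\ne0$, by the Schur orthogonality
relations.
\end{proof}

\end{document}
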